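\documentclass{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoreme}[theorem]{Théorème}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\bo}{\beta_1^{(2)}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}

\begin{document}
\title[Percolation at $p_u$ and $\ell^2$-Betti numbers]{Bernoulli percolation at $p_u$ and the first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}
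\keywords{Bernoulli percolation, uniqueness threshold, $\ell^2$-Betti numbers, orbit equivalence}

\begin{abstract}
We prove that $p_u$ lies outside the uniqueness phase for every Cayley graph of a finitely presented non-amenable group with vanishing first $\ell^2$-Betti number, and of a non-amenable group with an infinite amenable normal subgroup. Finite presentation cannot be dropped: we construct a one-ended non-amenable group with $\bo=0$ and $p_u=1$, which answers a question of Benjamini and Schramm. We also give a group with $\bo>0$ whose Bernoulli shift is non-approximable. Thus a conjecture of Hutchcroft and Pan fails in both directions, while one direction holds for finitely presented non-amenable groups.

\medskip
\noindent Résumé. Nous démontrons la non-unicité en $p_u$ pour les groupes non moyennables de présentation finie dont le premier nombre de Betti $\ell^2$ est nul, et nous construisons un groupe à un bout pour lequel $p_u=1$.
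\end{abstract}
\maketitle

\selectlanguage{french}
\section{Version française abrégée}

Gaboriau et Tucker-Drob \cite{GT} ont exclu $p_u$ de la phase d'unicité pour les groupes non moyennables engendrés par deux sous-groupes infinis de type fini qui commutent. Hutchcroft et Pan \cite{HP} conjecturent que ce phénomène est gouverné par l'annulation de $\bo$.

\begin{theoreme}
Soit $G$ un groupe non moyennable de type fini. Si $G$ est de présentation finie avec $\bo(G)=0$, ou s'il possède un sous-groupe distingué moyennable infini, alors aucun de ses graphes de Cayley ne présente d'unicité en $p_u$.
\end{theoreme}

La preuve, qui repose sur une inégalité de Talagrand, redonne aussi le cas des sous-groupes qui commutent. Deux exemples montrent ensuite que la conjecture, dans toute sa généralité, est fausse dans les deux sens.

\selectlanguage{english}
\section*{English version}
\section{Bernoulli bond percolation}

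Let $\cX$ be a Cayley graph of a finitely generated group $\Gamma$ with identity $o$. Give its edges independent uniform labels in $[0,1]$, and let $\omega_p$ consist of the edges with label at most $p$. Its components are the \emph{clusters}. We write $x\conn y$ when $x$ and $y$ lie in the same cluster, and $\tau_p(x,y)$ for the probability of this event. The values of $p$ that give exactly one infinite cluster form an interval with endpoints $p_u$ and $1$, the \emph{uniqueness phase}. The question is whether it contains $p_u$.

It does for groups with infinitely many ends, and for non-amenable planar Cayley graphs \cite{BS01}. It does not for infinite Kazhdan groups \cite{LS}, nor for product Cayley graphs of non-amenable products \cite{Pe}. Gaboriau and Tucker-Drob \cite{GT} extended the last result to all Cayley graphs of non-amenable groups generated by two commuting infinite finitely generated subgroups. Hutchcroft and Pan \cite{HP} added the groups with an amenable wq-normal subgroup of exponential growth. (An infinite subgroup $N\le G$ is \emph{wq-normal} if, whenever $N\le H\lneq G$, some $g\notin H$ has $gHg^{-1}\cap H$ infinite.)

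We follow \cite{HP} in working relative to a subgroup $G\le\Gamma$. A cluster is \emph{$G$-infinite} if it meets $G$ in an infinite set. For infinite subgroups $N\le G\le\Gamma$, the following facts are proved in \cite{HP}; the first is due to Lyons and Schramm \cite{LS} when $G=\Gamma$.
\begin{enumerate}
\item[(F1)] There is a unique $G$-infinite cluster if and only if $\inf_{g\in G}\tau_p(o,g)>0$.
\item[(F2)] If $N$ is amenable, there is at most one $N$-infinite cluster.
\item[(F3)] If $N$ is wq-normal in $G$, there is a unique $N$-infinite cluster if and only if there is a unique $G$-infinite cluster.
\end{enumerate}
The group $G$ is an \emph{obstacle to uniqueness} if, for all such $\Gamma$ and $\cX$, the set of $p$ giving a unique $G$-infinite cluster has no least element. Hutchcroft and Pan conjecture that an infinite finitely generated group is an obstacle if and only if it is not virtually cyclic and its first $\ell^2$-Betti number $\bo$ vanishes.

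\begin{theorem}[Non-uniqueness at $p_u$]\label{A}
Let $G$ be a finitely generated non-amenable group satisfying one of the following conditions:
\begin{enumerate}
\item[(a)] $G$ is finitely presented and $\bo(G)=0$;
\item[(b)] $G$ is a quotient of a finitely presented group $\tilde G$ with $H^1(\tilde G,\ell^2G)=0$;
\item[(c)] $G$ has an infinite amenable normal subgroup.
\end{enumerate}
Then $G$ is an obstacle to uniqueness. In particular, for every Cayley graph of $G$, the threshold $p_u$ is less than $1$ and lies outside the uniqueness phase.
\end{theorem}

Case (a) covers, for instance, the fundamental groups of closed hyperbolic manifolds of dimension at least $3$ and the groups $\mathbf F_n\rtimes\Z$, $n\ge2$ (see \cite{Lu}). Case (b) contains case (a), Kazhdan groups, and the groups of \cite{GT} described above; see Section~\ref{s:betti}. Case (c) removes the growth hypothesis of \cite{HP} for normal subgroups. By (F3), the conclusion passes to every group in which $G$ is wq-normal. Together with the inequality $p_c<p_u$ of the recent preprint \cite{OA}, which we do not use, the theorem gives infinitely many infinite clusters at $p_u$.

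Finite presentation cannot be removed from (a).

\begin{theorem}[One end and $p_u=1$]\label{B}
There is a one-ended non-amenable group $G$, generated by three involutions, such that $\bo(G)=0$ and $p_u=1$ for every Cayley graph of $G$. It has an abelian wq-normal subgroup.
\end{theorem}

Benjamini and Schramm \cite[Question 3]{BS96} asked whether $p_u<1$ for all one-ended transitive graphs. The answer is positive for Cayley graphs of finitely presented groups \cite{BB}, and Theorem~\ref{B} shows that it is negative in general. The other direction of the conjecture fails even for finitely presented groups. Non-approximability, introduced in \cite{GT}, is recalled in Section~\ref{s:approx}.

\begin{theorem}[An obstacle with $\bo>0$]\label{C}
The group
\[
G=\langle a,b,t\mid a^4,\ b^3,\ [t,b],\ [t,aba^{-1}]\rangle
\]
has $\bo(G)\ge1/12$. Its Bernoulli shift on $[0,1]^G$ is non-approximable, and $G$ is an obstacle to uniqueness.
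\end{theorem}

\section{$\ell^2$-Betti numbers of dense percolations}\label{s:betti}

For a graph $\eta$, let $\ell^2(\eta)$ be the space of square-summable antisymmetric edge functions. Write $df$ for the gradient of a function $f$ on the vertices, and $\cD_\eta(f)=\sum_{e\in\eta}df(e)^2$ for its energy. Let $\cH_\eta\subset\ell^2(\eta)$ be the orthogonal complement of the finite cycles and of the gradients of finitely supported functions.

Our random objects are equivariant functions on a free probability measure preserving (p.m.p.) $G$-space. An equivariant field of closed subspaces has a von Neumann dimension, namely the expected trace of the corresponding projection per element of $G$. A bounded equivariant field of operators $T$ has rank $\rk T=\dim\overline{\operatorname{ran}}\,T=\dim(\ker T)^\perp$. Consequently
\begin{equation}\label{rank}
\ker\Phi\subset\ker T\ \Longrightarrow\ \rk T\le\rk\Phi,
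\qquad\quad
\EE\|T^*\mathbf 1_o\|^2\le\|T\|^2\rk T,
\end{equation}
the second inequality being for $T$ with values in $\ell^2G$.

Let $\cG$ be the Cayley graph of $G$ for a finite symmetric generating set $S$. For an equivariant random subgraph $\eta\subset\cG$, put $\beta(\eta)=\dim\cH_\eta$. This is the first $\ell^2$-Betti number of the cluster equivalence relation $\cR_\eta$ \cite{Ga05}. Define
\[
\phi(\delta)=\sup\{\beta(\eta):\ \PP(e\notin\eta)\le\delta\text{ for every edge $e$ of }\cG\}.
\]

\begin{proposition}[Rates of vanishing]\label{rates}
Let $\cG$ be any Cayley graph of $G$.
\begin{enumerate}
\item If $G$ satisfies condition (b), then $\phi(\delta)=O(\delta)$.
\item If an amenable normal subgroup $N$ of $G$ contains an infinite conjugacy class of $G$, then $\phi(\delta)=O(\delta^{1/6})$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $G_L$ be the group presented by $S$ and the relations of $G$ of length at most $L$. Since $\tilde G$ is finitely presented, for large $L$ the map $\tilde G\to G$ factors through a surjection $\tilde G\to G_L$. Suppose $\xi\in\ell^2(\cG)$ is orthogonal to the cycles of length at most $L$. Summing $\xi$ along the path that starts at $x$ and is labelled by a word $w$ gives a number $c(w)(x)$, and $c$ is a cocycle of $G_L$ in the right regular representation of $G$. Its pullback to $\tilde G$ is a coboundary, so $\xi=df$ with $f\in\ell^2G$. If $\xi$ is also orthogonal to the gradients of finitely supported functions, then $\xi=0$.

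An element of $\cH_\eta$, extended by zero, is orthogonal to these gradients and to the cycles contained in $\eta$. It is therefore determined by its sums along the closed paths of length at most $L$ that are not contained in $\eta$. These paths have density $O(\delta)$, so $\beta(\eta)=O(\delta)$.

(2) We adapt Gaboriau's cost argument for normal subgroups \cite{Ga00}. For every $m$, the infinite conjugacy class contains distinct elements $k_1,\dots,k_m$ of length $O(m)$. Mark the vertices independently with probability $t$. For each oriented edge $(x,xs)$, choose equivariantly paths $\ell_i$ of length $O(m)$ that go from $x$ to $xk_i$, then along one edge to $xk_is$, then to $xs$. Let $\Psi$ consist of the oriented edges $(x,xs)$ of $\eta$ such that either $x$ is marked, or no $i$ has both $xk_i$ marked and $\ell_i\subset\eta$.

Since $xk_is\in xsN$, the relation $\cR_\eta$ is generated by $\Psi$ and $\mathcal F=\cR_\eta\cap\cR_N$, where $\cR_N$ is the orbit relation of $N$. The relation $\mathcal F$ is hyperfinite, so its cost is $1-\beta_0(\mathcal F)\le1-\beta_0(\cR_\eta)$. The inequality $\beta_1-\beta_0\le\operatorname{cost}-1$ of \cite{Ga02} gives
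\[
\beta(\eta)\le\operatorname{cost}(\Psi)\le|S|\bigl(t+(1-t)^m+O(m^2\delta)\bigr).
\]
Take $m=\lceil\delta^{-1/3}\rceil$ and $t=m^{-1/2}$.
\end{proof}

For $G$ finitely generated and non-amenable, $\bo(G)=0$ is equivalent to $H^1(G,\ell^2G)=0$ \cite{BV}, so (a) implies (b). A Kazhdan group satisfies (b) because it is a quotient of a finitely presented Kazhdan group \cite{Sh}.

Suppose finally that $G$ is non-amenable and generated by commuting infinite finitely generated subgroups $H_1,H_2$. One of them, say $H_2$, is non-amenable. Let $\tilde G=F_1\times F_2$, where $F_i$ is a free group of finite rank mapping onto $H_i$. Let $\nu$ be the uniform measure on a finite symmetric generating set of $F_2$; then $1-\nu$ is invertible on $\ell^2G$. Given a cocycle $c$, subtract a coboundary so that $\sum_k\nu(k)c(k)=0$. For $h\in F_1$ and $k\in F_2$ we have $(1-k)c(h)=(1-h)c(k)$. Averaging over $k$ gives $c(h)=0$. Then $c(k)$ is $H_1$-invariant, hence zero. So (b) holds.

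\section{Non-uniqueness at $p_u$}\label{s:main}

\begin{theorem}[Criterion]\label{crit}
Let $G$ be finitely generated and non-amenable. Suppose that, for every Cayley graph of $G$ and every $k$, we have $\phi(\delta)=O(|\log\delta|^{-k})$ as $\delta\to0$. Then $G$ is an obstacle to uniqueness.
\end{theorem}

Fix a Cayley graph $\cX$ of a group $\Gamma\ge G$, and suppose that $\omega_q$ has a unique $G$-infinite cluster. We must find $p<q$ with the same property. We define a probability $\delta(p)$ of local disconnection and show that, once it is small, it is zero. A small value of $\delta(p)$ leaves few harmonic functions. This forces large effective conductances, and Talagrand's inequality turns these into a better bound on $\delta(p)$ at the same $p$.

\subsection*{A non-amenable core}
This step plays the role of the non-amenable subgraphs of \cite{BLS}. For $r\ge2$, let $\kappa_r$ be the graph on $G$ in which two points are adjacent if they are joined by a path of length at most $r$ in $\omega_{q(1-1/r)}$. The cluster relations of the $\kappa_r$ increase to the relation of being connected in $\omega_q$. On a non-null set, the latter coincides with the orbit relation of $G$, so it is not hyperfinite. Hence some $\kappa_r$ is not hyperfinite. Fix this $r$ and put $p_0=q(1-1/r)$.

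By a theorem of Kaimanovich \cite{Ka}, a p.m.p. graphing of bounded degree that is not hyperfinite induces, on some non-null set, a graph with positive isoperimetric constant. Apply it on the space of configurations $\omega_{p_0}$. We obtain a random set $K\subset G$, an equivariant function of $\omega_{p_0}$ with $\theta=\PP(o\in K)>0$. By Cheeger's inequality, the graph $\kappa$ induced by $\kappa_r$ on $K$ satisfies
\begin{equation}\label{poinc}
\sum_{x\in K}f(x)^2\le C\,\cD_\kappa(f)\qquad(f\in\ell^2K).
\end{equation}
In particular, all components of $\kappa$ are infinite.

Choose a finite symmetric generating set $S$ of $G$ containing every $g\in G\setminus\{o\}$ with $d_\cX(o,g)\le r$. Let $\cG$ be the corresponding Cayley graph, with word length $|\cdot|$ and balls $B_j$ around $o$. Then $\kappa\subset\cG$. For $x\in G$, let $\pi(x)$ be a point of $K$ nearest to $x$ in $\cG$, with ties broken by a fixed equivariant rule.

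The representation of $G$ on the mean-zero functions of $\omega_{p_0}$ embeds in a multiple of the regular representation. So the action is mixing, and the simple random walk operator $M$ of $\cG$ has norm at most some $\rho<1$ on these functions. The function $M^j\mathbf 1_{\{o\in K\}}$ has mean $\theta$ and variance at most $\rho^{2j}\theta$, and it vanishes when $B_j\cap K=\emptyset$. Hence
\begin{equation}\label{tail}
\PP(B_j\cap K=\emptyset)\le\rho^{2j}/\theta .
\end{equation}

Put
\[
\delta(p)=\max_{s\in S}\PP\bigl(\pi(o)\nconn\pi(s)\text{ in }\omega_p\bigr).
\]
All of $K$ lies in the unique $G$-infinite cluster of $\omega_q$, so $\delta(p)\to0$ as $p\uparrow q$. If $\delta(p)=0$, then $K$ lies in a single cluster of $\omega_p$. In that case $\tau_p(o,g)\ge\PP(o,g\in K)$, which tends to $\theta^2$ as $g\to\infty$, and (F1) finishes the proof.

So fix $p_1\in(p_0,q)$, let $p\in[p_1,q)$, and assume $\delta=\delta(p)>0$. Write
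\[
\omega=\omega_p,\qquad \varepsilon=\delta+\phi(2\delta).
\]
Connections refer to $\omega$ unless stated otherwise. The positive constants $c,C$ may change from line to line, but \emph{they do not depend on $p$}. Given $\omega_{p_0}$, the other edges belong to $\omega$ independently with probability
\[
p'=\frac{p-p_0}{1-p_0},\qquad c\le p'\le p .
\]

For $R\ge r$, let $\eta$ consist of the edges $xy$ of $\cG$ such that $d_\cG(x,\pi(x))\le R$, $d_\cG(y,\pi(y))\le R$, and $\pi(x),\pi(y)$ are joined in $\omega$ by a path of length at most $R$. Then $\kappa\subset\eta$. Choose $R$ so large that $\PP(e\notin\eta)\le2\delta$ for all $e$. We have no control on $R$, and no constant will depend on it.

\subsection*{Harmonic parts}
Let $h\colon\Gamma\to\mathbb R$ have finite energy on $\omega$. Each edge of $\kappa$ is realized by a path of length at most $r$ in $\omega_{p_0}$, so $\cD_\kappa(h)\le C\cD_\omega(h)$. By \eqref{poinc}, the subspace $d(\ell^2K)$ is closed in $\ell^2(\kappa)$. Let $f_h\in\ell^2K$ be the function whose gradient is the orthogonal projection of $dh|_\kappa$ on this subspace, and put $\bar h=h|_K-f_h$. Then
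\begin{equation}\label{hardy}
\sum_{x\in K}\bigl(h(x)-\bar h(x)\bigr)^2\le C\,\cD_\omega(h).
\end{equation}
Note that $\bar h$ depends only on $h$ and $\omega_{p_0}$.

For each $g\in G\setminus\{o\}$, fix a path $\gamma_g$ in $\cX$ from $o$ to $g$, of length at most $C|g|$. Call a pair $(u,ug)$ \emph{$t$-bad} if $u,ug\in K$ and some function $h$ of finite energy satisfies
\[
|\bar h(u)-\bar h(ug)|^2>t\,\cD_{\omega\cup u\gamma_g}(h).
\]

\begin{lemma}\label{bad}
For $0<t\le1$, the pair $(u,ug)$ is $t$-bad with probability at most $C^{|g|}\varepsilon/t$.
\end{lemma}

\begin{proof}
Let $\nabla\subset\ell^2(\omega)$ be the closed subspace of gradients of functions of finite energy. Define $\Phi\colon\nabla\to\cH_\eta$ by sending $dh$ to the orthogonal projection of $d(h\circ\pi)|_\eta$. This operator is well defined, equivariant and bounded. Its norm depends on $R$, but we only use that $\rk\Phi\le\beta(\eta)\le\phi(2\delta)$.

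Let $U$ be the set of $u\in G$ such that $u,ug\in K$, the path $u\gamma_g$ lies in $\omega$, and $u,ug$ are in the same component of $\eta$. Define $T\colon\nabla\to\ell^2G$ by
\[
T(dh)(u)=\mathbf 1_U(u)\bigl(\bar h(u)-\bar h(ug)\bigr).
\]
Each edge of $\cX$ lies in at most $C|g|$ of the paths $u\gamma_g$. By Cauchy--Schwarz, $\sum_{u\in U}|h(u)-h(ug)|^2\le C|g|^2\cD_\omega(h)$. Together with \eqref{hardy}, this shows that $T$ is well defined and $\|T\|\le C|g|$.

We claim that $\ker\Phi\subset\ker T$. Suppose $\Phi(dh)=0$. Then $d(h\circ\pi)|_\eta$ is orthogonal both to the finite cycles and to $\cH_\eta$. So it is the limit in $\ell^2(\eta)$ of gradients $df_i$ of finitely supported functions. Recall that $\kappa\subset\eta$ and that $\pi$ is the identity on $K$. By \eqref{poinc}, the functions $f_i|_K$ converge in $\ell^2K$, and their limit is $f_h$. For $u\in U$, summing along a path of $\eta$ from $ug$ to $u$ gives
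\[
h(u)-h(ug)=\lim_i\bigl(f_i(u)-f_i(ug)\bigr)=f_h(u)-f_h(ug).
\]
Thus $T(dh)=0$, as claimed. Now \eqref{rank} gives $\EE\|T^*\mathbf 1_o\|^2\le C|g|^2\phi(2\delta)$.

Suppose that $(o,g)$ is $t$-bad and $\gamma_g\subset\omega$. Then either $o$ and $g$ lie in different components of $\eta$, which has probability at most $2|g|\delta$, or $\|T^*\mathbf 1_o\|^2>t$. Therefore
\[
\PP\bigl((o,g)\text{ is $t$-bad},\ \gamma_g\subset\omega\bigr)\le C|g|^2\varepsilon/t .
\]
Being $t$-bad is a function of $\omega_{p_0}$ and $\omega\setminus\gamma_g$. Given these, $\gamma_g\subset\omega$ has probability at least $(p')^{C|g|}$. The lemma follows.
\end{proof}

\subsection*{From conductance to connection}

\begin{lemma}\label{sets}
There are constants $A$ and $n_0$, independent of $p$, with the following property. Let $n\ge n_0$ and assume $\varepsilon\le n^{-A}$. Let $X,Y$ be disjoint $n$-element subsets of a connected set $W$ of vertices of $\cG$, with $|W|\le3n$. Then $\PP(X\nconn Y)\le2e^{-cn}$.
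\end{lemma}

\begin{proof}
Choose $j=O(\log n)$ with $3n\rho^{2j}/\theta\le1/8$, and consider three events:
\begin{enumerate}
\item[(i)] every point of $W$ is within distance $j$ of $K$;
\item[(ii)] $|X\cap K|\ge\theta n/2$ and $|Y\cap K|\ge\theta n/2$;
\item[(iii)] no pair $(u,ug)$ with $u\in WB_j$ and $0<|g|\le2j+1$ is $n^{-4}$-bad.
\end{enumerate}
For large $n_0$ and $A$, each fails with probability at most $1/8$. For (i), use \eqref{tail}. For (ii), mixing gives $\operatorname{Var}|X\cap K|=o(n^2)$ uniformly in $X$, and likewise for $Y$. For (iii), use Lemma~\ref{bad}: both the number of pairs and $C^{2j+1}$ are bounded by a fixed power of $n$.

Assume (i)--(iii). Let $h\colon\Gamma\to[0,1]$ equal $1$ on $X$ and $0$ on $Y$, and suppose $\cD_\omega(h)\le n$. Adding to $\omega$ a path $u\gamma_g$ as in (iii) raises the energy by at most $Cj\le n$. So for adjacent $w,w'\in W$,
\[
|\bar h(\pi(w))-\bar h(\pi(w'))|\le\sqrt2\,n^{-3/2}.
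\]
As $W$ is connected, $\bar h$ varies by at most $3\sqrt2\,n^{-1/2}\le1/3$ on $W\cap K$. Hence $|h-\bar h|\ge1/3$ on all of $X\cap K$ or on all of $Y\cap K$. By (ii) and \eqref{hardy}, $\cD_\omega(h)\ge cn$. We have shown that the free effective conductance
\[
\mathcal C(\omega)=\inf\{\cD_\omega(h):\ 0\le h\le1,\ h|_X=1,\ h|_Y=0\}
\]
is at least $cn$ with probability at least $1/2$.

Let $\Lambda$ be a ball of $\cX$ containing $X\cup Y$, and let $\mathcal A$ be the set of configurations on $\Lambda$ that do not connect $X$ to $Y$. Talagrand's convex distance inequality \cite[Theorem 4.1.1]{Ta} states that
\[
\PP(\mathcal A)\,\EE\,e^{d(\omega,\mathcal A)^2/4}\le1,
\qquad
d(\omega,\mathcal A)^2=\min_\nu\sum_{e\in\Lambda}\nu\{\xi:\xi(e)\ne\omega(e)\}^2,
\]
where $\nu$ ranges over the probability measures on $\mathcal A$. Given $\nu$, let $h(x)$ be the $\nu$-probability that $x$ is connected to $X$ in $\xi$. Then $h=1$ on $X$ and $h=0$ on $Y$. Moreover $|dh(e)|\le\nu\{\xi:\xi(e)\ne\omega(e)\}$ for every $e\in\omega\cap\Lambda$. Thus $d(\omega,\mathcal A)^2\ge\mathcal C(\omega\cap\Lambda)$.

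By compactness of $[0,1]^\Gamma$, the conductance $\mathcal C(\omega\cap\Lambda)$ increases to $\mathcal C(\omega)$ as $\Lambda$ exhausts $\cX$. We obtain $\PP(X\nconn Y)\,\EE\,e^{\mathcal C(\omega)/4}\le1$, and the lemma follows.
\end{proof}

To pass from fixed sets to clusters, we explore and then resample the boundary, in the manner of \cite{GM}. The resampling uses only the fixed gap between $p_0$ and $p_1$.

\begin{lemma}\label{points}
If $n\ge n_0$, $\varepsilon\le n^{-A}$ and $d_\cG(u,v)\le n$, then
\[
\PP(u,v\in K,\ u\nconn v)\le2e^{-cn}.
\]
\end{lemma}

\begin{proof}
Explore the $\omega_{p_0}$-cluster of $u$ breadth first, one edge at a time. Stop when the set $\hat X$ of vertices found contains an $n$-element set $X\subset G$ that contains $u$ and is connected in $\cG$. If $u\in K$, this happens in finite time, because the $\kappa$-component of $u$ is infinite. Do the same from $v$, obtaining $Y\subset\hat Y$. If $\hat X$ meets $\hat Y$, then $u\conn v$. So condition on an outcome in which both explorations stop and the two sets are disjoint.

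Every examined edge touches $\hat X\cup\hat Y$. The conditional law of $\omega$ therefore dominates the product measure $\mathbf Q$ with parameter $p'$ on the edges touching $\hat X\cup\hat Y$ and $p$ elsewhere. So $u\nconn v$ has conditional probability at most $\alpha=\mathbf Q(\hat X\nconn\hat Y)$. From now on we regard $X,Y,\hat X,\hat Y$ as fixed sets.

Fix $m$, depending only on $p_0$ and $p_1$, with $(1-p')^{m-1}\le1-p_0$. Then $(1-p')^m\le1-p$. Let $E_1$ be the set of edges touching $\hat X$, and $E_2$ the set of other edges touching $\hat Y$. Take $m$ percolations of parameter $p'$ on $E_1$, $m$ more on $E_2$, and one of parameter $p$ on the remaining edges, all independent. Their union dominates percolation of parameter $p$.

Choosing one layer on $E_1$ and one on $E_2$ gives $m^2$ configurations, each of law $\mathbf Q$. A shortest path from $\hat X$ to $\hat Y$ in the union uses one edge of $E_1$ and at most one of $E_2$, so it lies in one of these configurations. By Harris's inequality,
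\[
\alpha^{m^2}\le\PP(\hat X\nconn\hat Y)\le\PP(X\nconn Y).
\]
Apply Lemma~\ref{sets}, with $W$ the union of $X$, $Y$ and a geodesic of $\cG$ from $u$ to $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
If $B_j$ meets $K$, then $\pi(o),\pi(s)\in B_{j+2}$ for all $s\in S$. So when $n\ge n_0$, $\varepsilon\le n^{-A}$ and $2j+4\le n$, we get from \eqref{tail} and Lemma~\ref{points} that
\[
\delta\le\rho^{2j}/\theta+2|B_{j+2}|^2e^{-cn}.
\]
Take $j=\lfloor an\rfloor$ for a small constant $a>0$. After enlarging $n_0$, we obtain $c_0>0$, independent of $p$, such that
\[
n\ge n_0\ \text{ and }\ \delta+\phi(2\delta)\le n^{-A}\quad\Longrightarrow\quad\delta\le e^{-c_0n}.
\]
Put $n=\lfloor|\log\delta|/c_0\rfloor+1$. If $\delta$ is small enough, the hypothesis on $\phi$ ensures that the two conditions on the left hold. Then $\delta\le e^{-c_0n}<\delta$, which is absurd. Since $\delta(p)\to0$ as $p\uparrow q$, we conclude that $\delta(p)=0$ for some $p<q$.
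\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Proposition~\ref{rates} and Theorem~\ref{crit} cover all cases but one. In the remaining case, $N$ is an infinite amenable normal subgroup whose elements all have finite conjugacy classes in $G$. The constructions of $K$, $\pi$ and $\eta$ did not use the hypothesis on $\phi$, so we keep them. We may assume that $\delta=\delta(p)$ is positive and as small as we wish. Fix $p_2\in(p,q)$.

For $k\in N$, let $\eta_k=\{e\in\eta:ke\in\eta\}$. If $k$ is chosen uniformly from a conjugacy class $Q\subset N$, then $\eta_k$ is an invariant percolation on $\cG$ that omits each edge with probability at most $4\delta$. By mass transport and non-amenability, its component at $o$ is finite with probability at most $C\delta\le1/2$. So for some $k\in Q$, this component is infinite with probability at least $1/2$.

For $x$ in an infinite such component, we have $\pi(x)\conn\pi(o)$ and $\pi(kx)\conn\pi(k)$. Since $kx\in xQ$, the points $\pi(x)$ and $\pi(kx)$ stay within bounded distance of $x$. Thus the $\omega$-clusters of $\pi(o)$ and $\pi(k)$ come within bounded distance of each other at infinitely many places, and they are almost surely joined in $\omega_{p_2}$.

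As $N$ contains infinitely many conjugacy classes, $\PP(\pi(o)\conn\pi(k)\text{ in }\omega_{p_2})\ge1/2$ for infinitely many $k\in N$. Fix $j$ with $\PP(\pi(o)\notin B_j)\le1/8$. For these $k$, the sets $B_j$ and $kB_j$ are joined in $\omega_{p_2}$ with probability at least $1/4$, so $\tau_{p_2}(o,k)\ge c$ by Harris's inequality. By Fatou's lemma and ergodicity, $\omega_{p_2}$ almost surely has an $N$-infinite cluster. It is unique by (F2), and (F3) gives a unique $G$-infinite cluster.
\end{proof}

\section{A one-ended group with $p_u=1$}

The group will be an amalgam of two locally finite groups over an infinite subgroup $Z$. We add the generators of $Z$ one at a time, alternately from the two sides, and place each of them halfway around a very long dihedral cycle. Such an infinite sequence of foldings is reminiscent of Dunwoody's inaccessible group \cite{Du}.

\subsection*{The group}
We construct finite $2$-groups $M_n$, of order $m_n$, with proper subgroups $Z_n=\langle w_1,\dots,w_n\rangle\cong(\Z/2)^n$. Start with $M_0=\langle a\rangle\cong\Z/2$, $Z_0=\{o\}$, and $M_1=\langle b,w_1\rangle\cong(\Z/2)^2$.

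Let $n\ge2$. Since $Z_{n-2}$ is a proper subgroup of a finite $2$-group, there is a surjection $\chi\colon M_{n-2}\to\Z/2$ that is trivial on $Z_{n-2}$. Put
\[
Q_n=\mathbb F_2[M_{n-2}/Z_{n-2}]\rtimes M_{n-2},
\qquad
D_n=\langle\sigma,\sigma'\mid\sigma^2,\ \sigma'^2,\ (\sigma\sigma')^{2k_n}\rangle,
\]
where $k_n\ge|Q_n|$ is a power of $2$. Let $v\in Q_n$ be the basis vector of the trivial coset. Embed $M_{n-2}$ in $Q_n\times D_n$ by $x\mapsto(x,\sigma^{\chi(x)})$, and send $w_{n-1}$ to $(v,\sigma')$. This is an involution that commutes with $Z_{n-2}$ and lies outside it, so we have embedded $Z_{n-1}$ as well. Define
\[
M_n=\langle M_{n-2},w_{n-1}\rangle,\qquad w_n=\bigl(1,(\sigma\sigma')^{k_n}\bigr),\qquad Z_n=Z_{n-1}\times\langle w_n\rangle .
\]
The central involution $w_n$ lies in $M_n$, since it equals $(xw_{n-1})^{k_n}$ whenever $\chi(x)=1$.

For $z\in Z_{n-2}$ and $i,j\in\{0,1\}$, the element $zw_{n-1}^iw_n^j$ has vector coordinate $iv$ and dihedral coordinate $\sigma'^i(\sigma\sigma')^{jk_n}$. Hence $M_{n-2}\cap Z_n=Z_{n-2}$, and in particular $Z_n\ne M_n$. For $x\in M_{n-2}\setminus Z_{n-2}$, the coset $xw_{n-1}M_{n-2}$ misses $Z_n$, because its elements have vector coordinate $xv\notin\{0,v\}$.

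We have $4k_n\le m_n\le4k_n|Q_n|$, and $Q_n$ does not depend on $k_n$. So we can choose $k_n$ large enough that
\begin{equation}\label{kn}
m_n\ge m_{n-1}^2,\qquad\bigl(1-n^{-6|Q_n|}\bigr)^{2k_n-1}\le m_n^{-5}.
\end{equation}

The groups $A=\bigcup_nM_{2n}$ and $B=\bigcup_nM_{2n+1}$ both contain $Z=\bigcup_nZ_n$. Put $G=A*_ZB$. The observations above give, for $n\ge1$,
\begin{equation}\label{cosets}
M_n\cap Z=Z_n,\qquad xw_nM_{n-1}\cap Z=\emptyset\quad\text{for }x\in M_{n-1}\setminus Z .
\end{equation}

By induction on $n$, the involutions $a,b,w_1$ generate $G$. Since $Z$ has infinite index in $A$ and $B$, the group $G$ is non-amenable. Since $A$, $B$ and $Z$ are infinite and amenable, the Mayer--Vietoris sequence gives $\bo(G)=0$ (see \cite{Lu}). Groups with infinitely many ends have $\bo>0$, so $G$ has one end. Finally, $a$ commutes with every $w_{2n}$, $b$ commutes with every $w_{2n+1}$, and $w_1\in Z$. So $Z$ is wq-normal.

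\subsection*{The percolation}
Let $\cG$ be the cubic Cayley graph for $\{a,b,w_1\}$. In the Bass--Serre tree, place the edge $\{g,ga\}$ of $\cG$ over the vertex $gA$, and place $\{g,gb\}$ and $\{g,gw_1\}$ over $gB$. Deleting the tree edge $Z$ splits $\cG$ into two $Z$-invariant subgraphs $\cG_A$ and $\cG_B$, which share no edges and share only the vertices in $Z$.

The graph $\cG_A$ consists of the $a$-edges inside $A$ and of the graphs $x\cG_B$, $x\in A\setminus Z$, each attached along $xZ$. Thus a simple path in $\cG_A$ from $o$ to $Z$ is a sequence of \emph{steps} between points of $A$. A step is either an $a$-edge or an \emph{excursion}, that is, a path in $x\cG_B$ from some $x\in A\setminus Z$ to some $xz$ with $z\in Z$. The \emph{level} of this excursion is the least $n$ with $z\in Z_n$. The first step is not an excursion, so excursions are shorter than the whole path. The same description applies to $\cG_B$, with the edges labelled $b$ and $w_1$.

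Fix $p<1$. Write $\cG^{(n)}$ for $\cG_A$ if $n$ is even and for $\cG_B$ if $n$ is odd. Let $y_n(\ell)$ be the probability that $o$ is joined to $Z\setminus Z_{n-1}$ by an open path of length at most $\ell$ in $\cG^{(n)}$. Let $z_n(\ell)$ be the same probability in $\cG^{(n+1)}$.

\begin{lemma}\label{rec}
For $n\ge\max\{3,(1-p)^{-1}\}$ and $\ell\ge0$,
\[
y_n(\ell+1)\le m_n^{-5}+m_nz_n(\ell),\qquad
z_n(\ell+1)\le m_{n-1}z_{n+1}(\ell)+m_{n-1}^2y_n(\ell)^2 .
\]
\end{lemma}

\begin{proof}
Consider a simple open path as in the definition of $y_n(\ell+1)$. Its steps have endpoints in $M_n$ until it makes an excursion of level at least $n$. The probability that such an excursion starts from some point of $M_n$ is at most $m_nz_n(\ell)$.

If the path makes no such excursion, it ends in $Z_{n-1}w_n$ by \eqref{cosets}. Project $M_n$ to $D_n$, viewed as a cycle of length $4k_n$. Each step multiplies the projection by $1$, $\sigma$ or $\sigma'$, and the endpoint projects to distance at least $2k_n-1$ from the identity. So for each $1\le i\le2k_n-1$, the path enters the set $F_i\subset M_n$ of elements that project to distance $i$, and it enters these sets by distinct edges. At most $6|Q_n|$ edges touch $F_i$. By the van den Berg--Kesten (BK) inequality and \eqref{kn}, this case has probability at most
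\[
\bigl(1-(1-p)^{6|Q_n|}\bigr)^{2k_n-1}\le m_n^{-5}.
\]

Now consider a simple open path as in the definition of $z_n(\ell+1)$. Its steps have endpoints in $M_{n-1}$ until it makes an excursion of level at least $n$. It must make one, since $M_{n-1}\cap Z=Z_{n-1}$. Let $x\in M_{n-1}\setminus Z$ be the starting point of the first. The case where its level exceeds $n$ has probability at most $m_{n-1}z_{n+1}(\ell)$.

Otherwise this excursion ends in the coset $xw_nM_{n-1}$, which misses $Z$ by \eqref{cosets}. The path can leave this coset only by a second excursion of level at least $n$. The two excursions are edge-disjoint, and there are at most $m_{n-1}^2$ choices for their starting points. The BK inequality bounds the probability of this case by $m_{n-1}^2y_n(\ell)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We show by induction on $\ell$ that $y_n(\ell)\le2m_n^{-5}$ and $z_n(\ell)\le m_n^{-6}$ for all $n$ in the range of Lemma~\ref{rec}. Both quantities vanish for $\ell=0$. The induction step for $y_n$ is immediate. For $z_n$, the lemma and \eqref{kn} give
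\[
z_n(\ell+1)\le m_{n-1}m_{n+1}^{-6}+4m_{n-1}^2m_n^{-10}\le m_n^{-11}+4m_n^{-9}\le m_n^{-6}.
\]
An open path from $o$ to $w_n$ contains a path from $Z_{n-1}$ to $Z\setminus Z_{n-1}$ that lies in $\cG_A$ or in $\cG_B$. Therefore
\[
\tau_p(o,w_n)\le|Z_{n-1}|\,(2m_n^{-5}+m_n^{-6})\le3m_n^{-4}\longrightarrow0 .
\]
By (F1), $p$ is not in the uniqueness phase. Since $p<1$ was arbitrary, $p_u(\cG)=1$.

For another Cayley graph $\cG'$ of $G$, we use a standard comparison. Represent the edges of $\cG'$ by paths in $\cG$ of length at most $L$, using each edge of $\cG$ at most $N$ times. Give each edge of each path an independent bit, equal to $1$ with probability $p^{1/L}$. Open an edge of $\cG'$ if all the bits on its path are $1$, and open an edge of $\cG$ if some bit on it is $1$. This shows that the two-point function of $\cG'$ at $p$ is at most that of $\cG$ at $1-(1-p^{1/L})^N<1$. Hence $p_u(\cG')=1$.
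\end{proof}

\section{Approximations of standard equivalence relations}\label{s:approx}

Following \cite{GT}, a p.m.p. equivalence relation $\cR$ is \emph{non-approximable} if, whenever it is the increasing union of subrelations $\cR_n$, some $\cR_n$ agrees with $\cR$ on a non-null set. We use the effective non-approximability theorem of \cite{GT} in the following form.

\medskip\noindent\emph{Let $H=H_1\times H_2$ be finitely generated and act in a p.m.p. way on $(X,\mu)$, with $H_1$ strongly ergodic and $H_2$ ergodic. If subrelations $\cR_n$ increase to the orbit relation $\cR_H$, then for every $\epsilon>0$ and all large $n$, the relations $\cR_n$ and $\cR_H$ agree on a set of measure greater than $1-\epsilon$.}

\medskip
The group of Theorem~\ref{C} is the amalgam $G=H*_FG_0$, where
\[
G_0=\langle a,b\rangle\cong\Z/4*\Z/3,\qquad F=\langle b,aba^{-1}\rangle\cong\Z/3*\Z/3,\qquad H=F\times\langle t\rangle .
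\]
All these groups are infinite, so the Mayer--Vietoris sequence gives
\[
\bo(G)\ge\bo(G_0)-\bo(F)=\tfrac5{12}-\tfrac13=\tfrac1{12}.
\]

The next lemma is an instance of the known principle that sparse factors of i.i.d. on trees cannot branch; see \cite{CMP,Fr}. We include the usual counting proof.

\begin{lemma}\label{sparse}
There is $\epsilon_0>0$ with the following property. Let $W$ be a $b$-invariant Borel set in a Bernoulli shift of $G_0$. Suppose that almost no $\langle a\rangle$-orbit meets $W$ in exactly one point. Then $\mu(W)=0$ or $\mu(W)>\epsilon_0$.
\end{lemma}

\begin{proof}
Suppose $0<\epsilon=\mu(W)\le\epsilon_0$. Let $N$ be a large multiple of $12$. Let $a$ act on $\{1,\dots,N\}$ as a fixed product of $N/4$ disjoint $4$-cycles, and $b$ as a uniformly random product of $N/3$ disjoint $3$-cycles. These random actions converge locally to the free action of $G_0$.

Label the points independently and apply a finite-range approximation of $\mathbf 1_W$. The resulting set has density close to $\epsilon$ and satisfies the two conditions on $W$ up to an arbitrarily small proportion of errors. Discard its incomplete $\langle b\rangle$-orbits. With probability at least $1/2$, we obtain a $b$-invariant set, of some size $u\in[\epsilon N/2,2\epsilon N]$, that meets at most $3u/5$ orbits of $\langle a\rangle$.

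On the other hand, the number of $u$-element sets meeting at most $3u/5$ such orbits is at most $(CN/u)^{3u/5}$, with $C$ an absolute constant. Each is $b$-invariant with probability zero unless $3$ divides $u$, and otherwise with probability
\[
\binom{N/3}{u/3}\Big/\binom Nu\le e^{u/3}(u/N)^{2u/3}.
\]
Since $2/3>3/5$, the product of these two bounds is at most $2^{-u}$ when $\epsilon_0$ is small. The sum over $u\ge\epsilon N/2$ tends to zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let subrelations $\cR_n$ increase to the orbit relation $\cR_G$ of the Bernoulli shift, and put $\epsilon=\epsilon_0/3$. The non-amenable group $F$ acts strongly ergodically, and $t$ acts ergodically. So for large $n$ there is a set $Y$ with $\mu(Y)>1-\epsilon$ and $\cR_H{\upharpoonright}Y\subset\cR_n$. We may also assume $\mu\{x:(x,ax)\notin\cR_n\}<\epsilon$.

Almost every $H$-orbit meets $Y$. Let $c(x)$ be the $\cR_n$-class containing $Hx\cap Y$, and put
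\[
W=\{x:c(x)\ne c(ax)\}.
\]
Then $\mu(W)\le3\epsilon$. The set $W$ is $b$-invariant, because $c$ is $H$-invariant and both $b$ and $aba^{-1}$ lie in $H$. No $\langle a\rangle$-orbit meets $W$ in exactly one point, because a function on a cycle cannot change value exactly once. The restriction of the action to $G_0$ is a Bernoulli shift, so Lemma~\ref{sparse} gives $\mu(W)=0$. Hence $c$ is $G$-invariant, and $\cR_n$ agrees with $\cR_G$ on $Y$. This proves non-approximability.

We deduce the statement on percolation as in \cite{GT,HP}. Suppose that $\omega_q$ has a unique $G$-infinite cluster in a Cayley graph of $\Gamma\ge G$. The edge labels can be realized as a $G$-factor of $[0,1]^G$. Choose equivariantly a map $\pi$ from $G$ to the points of $G$ in that cluster. As $p\uparrow q$, the relations ``$\pi(x)\conn\pi(y)$ in $\omega_p$'' increase to $\cR_G$. By non-approximability, for some $p<q$ there is a nonempty equivariant random subset of $G$ that lies in a single cluster of $\omega_p$. By mixing, $\inf_{g\in G}\tau_p(o,g)>0$, and (F1) applies.
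\end{proof}

The last argument works for any infinite group. So the group of Theorem~\ref{B} has an approximable Bernoulli shift, although it is non-amenable with $\bo=0$. Two questions remain open here. Our method needs non-amenability and says nothing about the amenable case of the conjecture of \cite{HP}. It also uses the insertion tolerance of Bernoulli percolation, and we do not know whether the Bernoulli shift of every group in Theorem~\ref{A}(a) is non-approximable.

\end{document}
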